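\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Geometric Time-Space Trade-offs Below the Sorting Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $n$ points or line segments with integer coordinates of
$O(\log n)$ bits, stored in a read-only array. With $O(s)$ words of
workspace, sorting takes $\Omega(n^2/(s\log n))$ time. The trade-offs for
Voronoi diagrams and convex hulls stop at the same bound, up to
logarithmic factors. We show that several classic applications of these
structures are polynomially easier than sorting. For every $\eps>0$ there
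is a $\delta>0$ such that, for $2^{(\log n)^{2/3}}\le s\le n^{1-\eps}$,
expected time $O(n^2/s^{1+\delta})$ and $O(s)$ words suffice to find the
diameter of a point set in two or three dimensions, to find a bichromatic
closest pair in the plane, to detect an intersection among segments, and
to test whether a polygon is simple. These results follow from a general
method for searching the conflict lists of a random sample without ever
assembling them.
\end{abstract}

\section{Introduction}

An algorithm that has little memory and may not change its input must read
the input many times. Sorting is the standard example: for integers of
$O(\log n)$ bits, the product of the time and the number of workspace bits
is $\Omega(n^2)$~\cite{Beame,BC}.

This bound has become the yardstick for geometric algorithms with limited
workspace; see the survey~\cite{survey}. Korman \emph{et al.}~\cite{Korman}
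use random sampling to report a planar Voronoi diagram with $O(s)$ words in
$O((n^2/s)\log s+n\log s\log^*s)$ expected time, and Banyassady
\emph{et al.}~\cite{Ban} achieve $O((n^2/s)\log s)$ deterministically.
Often, however, the diagram is only a means to a short answer, such as a
diameter or a closest red-blue pair. The sorting bound rests on the length
of the output, so it says nothing about these problems. Are they as hard
as sorting nonetheless?

For the problems considered here, about $n^2/s$ time is easy to obtain by
running a near-linear algorithm on every pair of blocks of $s$ objects
(cf.~\cite{EK}). We know of no published bound that improves on this by
more than logarithmic factors. For deterministic comparison algorithms,
even element distinctness needs a time-space product of
$n^{2-o(1)}$~\cite{Yao}. On the word RAM, element distinctness can be
solved faster by collision finding~\cite{BCM,CJWW}, but that method needs
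the two sought objects to have a common, easily computed key. No such key
is apparent for the endpoints of a diameter or for two crossing segments.
Catalytic algorithms also beat the sorting bound, in a suitable output
model~\cite{MSW}, but they write to a large borrowed memory.

We work on a word RAM with words of $\Theta(\log n)$ bits and a source of
random numbers. The input $S$ is a read-only array of $n$ objects, in any
order, whose coordinates are integers of absolute value $n^{O(1)}$. There
are $O(s)$ writable words and no other memory. We do not assume general
position.

For any fixed $\eps>0$ and $2^{(\log n)^{2/3}}\le s\le n^{1-\eps}$, we
obtain Las Vegas algorithms with expected time $O(n^2/s^{1+\delta})$, where
$\delta>0$ is a constant. They compute the diameter in $\R^2$ and $\R^3$
and the bichromatic closest pair in $\R^2$, detect an intersection among
segments, and test a polygon for simplicity. Thus, for polynomial $s$, the
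time-space product is $n^{2-\Omega(1)}$, and these problems are strictly
easier than sorting. The bound holds for every search for a pair of objects
that has a linear-size divide-and-conquer rule in the style of Clarkson and
Shor~\cite{CS}; see Section~\ref{sec:geo}. The constant $\delta$ is very
small.

The bottleneck in such algorithms is that a scan of the input can collect
only $s$ words of conflict lists. In effect, one reads a table by rows and
needs it by columns. In Section~\ref{sec:table}, we evaluate a function on
all columns with polynomially fewer scans, without reconstructing any
column. Two known tools enter. The first splits the table into a part that
many columns share and a part that depends on few rows. It is a variant of
the geometric Ruzsa--Szemer\'edi graphs of Alon, Moitra, and
Sudakov~\cite{AMS}, used as in coded caching~\cite{STD}, and is akin to the
non-rigidity result of Dvir and Edelman~\cite{DE}. The second lets us apply
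nonlinear functions to split data. It is the matching-vector identity
behind the retrieval scheme of Dvir and Gopi~\cite{DG} and the distributed
point functions of Boyle \emph{et al.}~\cite{BGIK}; matching vectors have
also been used in catalytic computation~\cite{HPR}. We prove both tools in
the form that we need. Our contribution is to combine them so that every
term of the resulting expansion is cheap, and to apply this to geometric
searching.

\section{A Time-Space Trade-Off for Tables}\label{sec:table}

Let $\F$ be a prime field with $n<|\F|\le 2n$. Let $\Sigma=\{0,1\}^b$,
where $2\le b=O(\log n)$. We call the elements of $\Sigma$ \emph{digits},
and we write $[m]=\{1,\dots,m\}$.

Let $X$ be a table with a set $I$ of $k$ rows and with $\Lambda\ge2$
columns. Each cell $X[i,\ell]$ is a string of $m$ digits. The only access
to $X$ is a \emph{read}, which returns one row. We describe column $\ell$
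by the vector $E_\ell\in\F^{I\times[m]\times\Sigma}$, where
$E_\ell(i,e,y)$ is $1$ if the $e$th digit of $X[i,\ell]$ is $y$, and $0$
otherwise. Given a map $T$ that is linear in each of its $D$ arguments,
for a constant $D$, we want to find
\[
  T(E_\ell,\dots,E_\ell)\qquad\text{for all }\ell\in[\Lambda].
\]
There is room for little more than one column, so the obvious method uses
about $k\Lambda$ reads.

\subsection{Splitting a Table}

Set $d=\lceil 8\ln\Lambda\rceil$. We pick
$c_1,\dots,c_\Lambda\in\{-1,1\}^d$ with $\ip{c_\ell}{c_{\ell'}}\le d/2$ for
$\ell\ne\ell'$. By Hoeffding's inequality, a chosen vector rules out at
most a fraction $e^{-d/8}\le1/\Lambda$ of all vectors. Hence a greedy
search succeeds, in time $\Lambda^{O(1)}$.

The rows are indexed by a product
\[
  I=\prod_\nu\{-q_\nu,\dots,q_\nu\}^d
\]
of constantly many \emph{components} $\nu$. The positive integers $q_\nu$
are fixed later. We write $i\pm_\nu c$ for the result of adding $\pm c$ to
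the component $i_\nu$ of $i$. Let $I^+_\nu$ be the product in which
$q_\nu$ is replaced by $q_\nu+1$, and let
\[
  N_\nu(\ell)=\{i\in I: |\ip{i_\nu}{c_\ell}|\ge d/4\}.
\]
Let $Y$ be any $I\times[\Lambda]$ table with entries in an abelian group,
extended by zero outside $I$. To \emph{split $Y$ along $\nu$}, we set
\[
  Z[j]=\sum_{\ell'\in[\Lambda]}Y[j-_\nu c_{\ell'},\ell']
  \quad(j\in I_\nu^+),\qquad
  Y^\sh[i,\ell]=
  \begin{cases}
    0&\text{if }i\in N_\nu(\ell),\\
    Z[i+_\nu c_\ell]&\text{otherwise.}
  \end{cases}
\]
We call $Y^\sh$ the \emph{shared part} and $Y^\loc=Y-Y^\sh$ the
\emph{local part}.

\begin{lemma}\label{lem:split}
Let $q=q_\nu$.
(i) The set $I_\nu^+$ can be divided into at most $6\Lambda^{8/q}$
\emph{chunks} of at most $k$ consecutive indices.
(ii) We have $|N_\nu(\ell)|\le2k\Lambda^{-1/(4q^2)}$.
(iii) Storing $O(k)$ group elements, we can compute $Z$ on one chunk by
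reading each row of $Y$ once, and column $\ell$ of $Y^\loc$ by reading each
row in $N_\nu(\ell)$ once. The rows may come in any order.
\end{lemma}

\begin{proof}
For (i), note that
$|I^+_\nu|/k=(1+\frac{2}{2q+1})^d\le e^{d/q}\le 3\Lambda^{8/q}$.
For a random row $i$, the number $\ip{i_\nu}{c_\ell}$ is a sum of $d$
independent variables in $[-q,q]$ with mean zero. By Hoeffding's
inequality, $\Pr[i\in N_\nu(\ell)]\le2e^{-d/(32q^2)}$, which gives (ii).

The first claim in (iii) holds because each entry of $Y$ contributes to one
entry of $Z$. For $i\in N_\nu(\ell)$, we have $Y^\loc[i,\ell]=Y[i,\ell]$.
For all other $i$,
\[
  Y^\loc[i,\ell]=-\sum_{\ell'\ne\ell}Y[i+_\nu(c_\ell-c_{\ell'}),\ell'].
\]
Every row of $I$ that occurs in this sum lies in $N_\nu(\ell)$, since
$\ip{i_\nu+c_\ell-c_{\ell'}}{c_\ell}>-d/4+d-d/2=d/4$. Thus we can
accumulate all $k$ sums while reading these rows.
\end{proof}

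\subsection{Splitting a Digit}

Splitting the vectors $E_\ell$ directly would cost a factor $2^b$ in space.
We use a much shorter encoding, following Frankl and Wilson~\cite{FW} and
Grolmusz~\cite{Gro}.

\begin{lemma}\label{lem:mv}
For some $w=2^{O(\sqrt b\log b)}$, there are vectors $a_x,a'_x\in\F^w$ and
$u_x,u'_x\in\F_2^w$, computable from $x\in\Sigma$ in $O(w)$ time, with the
following property. Suppose that $u_x=\lambda+\sigma$, and let
$g=\frac12(-1)^{\ip{\lambda}{u'_x}}a_x$. Then, for all $y\in\Sigma$,
\begin{equation}\label{eq:mv}
  \ip{g}{a'_y}\Big((-1)^{\ip{\lambda}{u'_y}}-(-1)^{\ip{\sigma}{u'_y}}\Big)
  =\begin{cases}1&\text{if }x=y,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $z$ be the power of two in $[\sqrt b,2\sqrt b)$, and let
$f=\sum_e(x_e+y_e-2x_ey_e)$ be the Hamming distance of $x$ and $y$. Set
\[
  A(x,y)=\prod_{j=1}^{\lfloor b/z\rfloor}\Big(1-\frac{f}{jz}\Big)\in\F,
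  \qquad
  B(x,y)=\sum_{j=0}^{z-1}\binom fj\in\F_2 .
\]
By Lucas's theorem, $B(x,y)\equiv2^{f\bmod z}\pmod 2$, so $B(x,y)=1$
exactly if $z$ divides $f$. Hence $A=B=1$ if $x=y$, and one of $A$, $B$
vanishes if $x\ne y$.

Modulo $2$, the number $\binom fj$ is the $j$th elementary symmetric
polynomial in the sums $x_e+y_e$. Thus $A$ and $B$ have degree at most
$2\sqrt b$ in the bits of $x$. Let $a_x$ and $u_x$ list the multilinear
monomials in $x$ up to this degree, and let $a'_y$ and $u'_y$ list their
coefficients in $A$ and $B$. Then $A=\ip{a_x}{a'_y}$ and
$B=\ip{u_x}{u'_y}$. The length of these vectors and the time to compute
them are $2^{O(\sqrt b\log b)}$, and we pad them with zeros to a length $w$
that bounds both.

If $B=0$, the two signs in~\eqref{eq:mv} agree, and the left side is $0$.
If $B=1$, they differ, and the left side is
$(-1)^{\ip{\lambda}{u'_x}+\ip{\lambda}{u'_y}}A$. This is $1$ for $x=y$ and
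$0$ for $x\ne y$.
\end{proof}

\subsection{Combining the Splits}

We will split each of the $D$ arguments of $T$ twice. Shared parts force us
to loop over chunks, and local parts must be recomputed inside these loops.
Hence, in every term, each local part has to save more than all shared
parts cost together. We achieve this by letting each split depend on the
outcomes of the earlier ones.

Consider a complete binary tree in which every inner node $\nu$ has a
\emph{shared} child, a \emph{local} child, and a positive integer label
$q_\nu$. Fix $\eta>0$. For a leaf, let $\rho$ be the sum of $8/q_\nu$ over
the nodes $\nu$ at which its root path takes the shared child. Let $\theta$
be the minimum of $\eta$ and of the values $1/(4q_\nu^2)$ over the nodes at
which it takes the local child.

\begin{lemma}\label{lem:labels}
For every height and every $\eta>0$, there are labels such that
$\rho<\theta$ at all leaves.
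\end{lemma}

\begin{proof}
We use induction on the height. For height $0$, we have $\rho=0<\eta$.
Otherwise, first label the shared subtree of the root for the value $\eta$.
Let $\gamma'>0$ be the smallest difference $\theta-\rho$ in this subtree,
and give the root a label $q$ with $8/q<\gamma'$. Then label the local
subtree for the value $\min\{\eta,1/(4q^2)\}$.
\end{proof}

\begin{theorem}\label{thm:table}
For every $D\ge1$ there are constants $\gamma>0$ and $\kappa$ such that for
every $\Lambda\ge2$ there is a $k\in[\Lambda^8,\Lambda^\kappa]$ with the
following property. Let $X$ have $k$ rows and $\Lambda$ columns. Let $T$ be
a $D$-linear map into $\F^\mu$ that can be evaluated in $\tau$ steps and
$O(\mu)$ words, given access to the coordinates of its arguments. Then we
can compute $T(E_\ell,\dots,E_\ell)$ for all $\ell$ with
$O(k\Lambda^{1-\gamma})$ reads, $O(kmw+\Lambda\mu)$ words, and
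$\Lambda^{O(1)}w(m+\tau)$ additional time.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:labels} with height $2D$ and $\eta=1$, and let
$\gamma$ be the minimum of $\theta-\rho$ over the leaves. The row set $I$
has one component for each inner node $\nu$. There are at least three
components, each of size between $3^d\ge\Lambda^8$ and $\Lambda^{O(1)}$.

\emph{The expansion.} We attach to each node a term that depends on $\ell$,
such that the term of an inner node is the sum of the terms of its
children. The root gets $T(E_\ell,\dots,E_\ell)$.

A node $\nu$ of depth $2(j-1)$ rewrites the $j$th argument, which is still
$E_\ell$. Let $U$ be the table obtained from $X$ by replacing each digit
$x$ with $u_x$, and split $U$ along $\nu$. For the $e$th digit $x$ of
$X[i,\ell]$, this gives $u_x=\lambda+\sigma$, with $\lambda$ taken from
$U^\sh$ and $\sigma$ from $U^\loc$. Let $g$ be as in Lemma~\ref{lem:mv},
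and let $G$ be the table of all these vectors $g$. Define
\[
  \widehat G_\ell(i,e,y)=\ip{g}{a'_y},\qquad
  V^\sh_\ell(i,e,y)=(-1)^{\ip{\lambda}{u'_y}},\qquad
  V^\loc_\ell(i,e,y)=-(-1)^{\ip{\sigma}{u'_y}}.
\]
With $\circ$ denoting the coordinatewise product, \eqref{eq:mv} says that
\[
  E_\ell=\widehat G_\ell\circ V_\ell^\sh+\widehat G_\ell\circ V_\ell^\loc .
\]
The shared child of $\nu$ receives the first summand as its $j$th argument,
and the local child receives the second. Each child $\nu'$ then splits $G$
along its own component $\nu'$. Since $\widehat G_\ell$ is linear in $G$,
this gives $\widehat G_\ell=\widehat G^\sh_\ell+\widehat G^\loc_\ell$, and
the two summands go to the corresponding children of $\nu'$.

The term of a leaf now has $2D$ \emph{factors}, one for each inner node on
its root path, and it is linear in each of them. A factor is shared or
local according to the child that the path takes.

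\emph{Reading $U$ and $G$.} A row of $U$ costs one read. For the table $G$
of a node $\nu$, call a maximal set of rows that agree outside component
$\nu$ a \emph{$\nu$-line}. The split along $\nu$ combines only rows of the
same $\nu$-line. Therefore the rows of $X$ in a $\nu$-line determine the
rows of $G$ in it. A $\nu$-line has at most $k/\Lambda$ rows, so its part
of $X$ fits into $O(km)$ words. The table $G$ is split along a component
$\nu'\ne\nu$, and so both $I$ and $N_{\nu'}(\ell)$ are unions of
$\nu$-lines. Going line by line, we can supply the rows of $G$ required by
Lemma~\ref{lem:split}(iii) at one read per row.

\emph{Evaluating a leaf.} In a shared factor that belongs to a node $\nu$,
coordinate $(i,e,y)$ depends on the data only through the entry
$Z[i+_\nu c_\ell]$ of that split. We write the factor as a sum over the
chunks of $I_\nu^+$. The summand for a chunk keeps the coordinates for
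which $i+_\nu c_\ell$ lies in the chunk, and it is zero elsewhere. By
multilinearity and Lemma~\ref{lem:split}(i), the term of the leaf becomes a
sum over $O(\Lambda^\rho)$ choices of one chunk per shared factor.

For each choice, we compute and store the chosen chunks, using $O(k)$
reads. They do not depend on $\ell$. Then we go through the columns. For
column $\ell$, we compute and store column $\ell$ of each local part in the
term. By Lemma~\ref{lem:split}, this takes $O(k\Lambda^{-\theta})$ reads.
Any coordinate of any factor can now be found in $O(w+d)$ time. We evaluate
$T$ and add the result to an accumulator for $\ell$. As $\theta\le1$, the
number of reads for the leaf is
\[
  O\big(\Lambda^\rho(k+k\Lambda^{1-\theta})\big)=O(k\Lambda^{1-\gamma}).
\]
There are $4^D=O(1)$ leaves. At any moment we store $O(1)$ chunks, columns,
and lines, each of $O(kmw)$ words, and $\Lambda$ accumulators. Apart from
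the reads, we perform $\Lambda^{O(1)}$ operations on cells and
$\Lambda^{O(1)}$ evaluations of $T$.
\end{proof}

\section{Geometric Searching}\label{sec:geo}

An \emph{object} is a tuple of $O(1)$ integers with $O(\log n)$ bits, one
of which is its position in the array. A \emph{witness} is a pair of
objects that satisfies a fixed Boolean combination of polynomial
inequalities with integer coefficients. We want to find a witness in $S$,
if there is one. A \emph{range} is a set of objects from a fixed family
whose members have descriptions of $O(\log n)$ bits and membership tests
that take $(\log n)^{O(1)}$ time.

A \emph{sampling rule} receives a nonempty set $R$ of at most $r$ objects
that contains no witness. It produces $O(r)$ ranges, each containing at
most one object of $R$, and it assigns to every object one of these ranges
as its \emph{home}. Computing the ranges, or the home of a given object,
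takes $(r\log n)^{O(1)}$ time. We require:
\begin{quote}
$(*)$ If a set $Q\supseteq R$ contains a witness, then $Q$ contains a
witness such that, for one of the ranges $\Delta$, each of its two members
lies in $\Delta$ or has home $\Delta$.
\end{quote}
We first show that any sampling rule yields a fast algorithm, and then we
give the rules for our problems.

\subsection{From Sampling Rules to Algorithms}

Fix $\eps>0$, let $2^{(\log n)^{2/3}}\le s\le n^{1-\eps}$, and assume that
$n$ is large. We begin by expressing the witness test as a multilinear
form. We write each coordinate as a difference of two nonnegative integers,
and we cut these into $h$ digits of $b=O((\log n)/h)$ bits each.

\begin{lemma}\label{lem:form}
For a suitable constant $h$, there are a constant $D$, a sequence of $D$
digit positions in a pair of objects, and a $D$-linear form $T_0$ on
$\F^\Sigma$ with the following properties. On the indicator vectors of the
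digits at these positions, $T_0$ is $1$ if the pair is a witness and $0$
otherwise. On arbitrary vectors, $T_0$ can be evaluated in $O(n^{\eps/2})$
steps and $O(1)$ words.
\end{lemma}

\begin{proof}
Let $\Pi$ be one of the polynomials in the test. Substituting the digit
expansions gives $\Pi=\sum_e2^{be}\Pi_e$, where $e$ takes $O(h)$ values and
each $\Pi_e$ is a sum of $h^{O(1)}$ monomials in the digits, with bounded
degrees and coefficients. An automaton finds the sign of $\Pi$ as in long
multiplication. For $e=0,1,\dots$, it reads the digits of each monomial of
$\Pi_e$, multiplies them, and adds the monomial to an accumulator. Then it
divides the accumulator by $2^b$, rounding down, and it remembers whether
any remainder was nonzero. Treating the polynomials in turn, the automaton
decides the test with $D=h^{O(1)}$ digit reads in a fixed order. On any
sequence of digits, its state has $O(b)$ bits, with a constant independent
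of $h$.

Let $T_0(z_1,\dots,z_D)=\sum\prod_jz_j(y_j)$, where the sum is over the
accepted sequences $(y_1,\dots,y_D)$. This is a sum of entries of a product
of $D$ weighted transition matrices of dimension $2^{O(b)}$. We compute an
entry by recursive halving, summing over the middle state. This takes
$O(\log D)$ words and $2^{O(b\log D)}=n^{O((\log h)/h)}$ steps, which is
$O(n^{\eps/2})$ for large enough $h$.
\end{proof}

Let $\gamma$ be the constant of Theorem~\ref{thm:table} for this $D$. Set
$\Lambda=\lfloor s^\alpha\rfloor$ and $r=\lfloor\Lambda^\beta\rfloor$, for
small constants $\alpha,\beta>0$ chosen at the end, and let $k$ be as in
the theorem. Since $\log r=\Omega((\log n)^{2/3})$, both $\log n$ and $w$
are $r^{o(1)}$. Below, the exponents in $r^{O(1)}$ and $\Lambda^{O(1)}$ do
not depend on $\alpha$ or $\beta$.

We define a random \emph{search tree} whose nodes are subsets of $S$. Let
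$C$ be a large constant and $n_j=n(C(\log n)/r)^j$. The root is $S$, and a
node $Q$ of depth $j$ has at most $n_j$ objects. It is a leaf if
$n_j\le k$. Otherwise, we \emph{expand} it as follows.

We draw $r$ objects from $Q$, independently and uniformly. If this sample
contains a witness, we are done. If not, we apply the sampling rule. We
\emph{abort} if some range contains more than $n_{j+1}/2$ objects of $Q$.
For each range $\Delta$, we cut the objects of $Q$ with home $\Delta$, in
array order, into pieces of size $\lceil n_j/r\rceil$, followed by one
smaller and possibly empty piece. Each piece, together with $Q\cap\Delta$,
forms a child; empty children are dropped. Thus $Q$ has at most $Cr$
children, each with at most $n_{j+1}$ objects. By $(*)$, if $S$ contains a
witness and we do not abort, then some sample or some leaf contains one.

\begin{lemma}\label{lem:tree}
The search tree has at most $r^{O(1)}n/k$ nodes, and their total size is at
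most $r^{O(1)}n$. We abort with probability at most $1/n$.
\end{lemma}

\begin{proof}
The height is $O(\log n/\log r)=O((\log n)^{1/3})$. The number of nodes of
depth $j$ is at most $(Cr)^j=(n/n_j)(C^2\log n)^j\le rn/n_j$, and
$n_j\ge k/r$ at every depth. This gives both bounds.

If we abort at $Q$, then some range, with at most one object removed, has
at least $n_{j+1}/4$ objects in $Q$ and none in the sample. For a fixed
set, this has probability at most
$(1-n_{j+1}/(4n_j))^r\le e^{-(C/4)\log n}$. There are $n^{O(1)}$ such sets
and at most $n^2$ nodes, so a union bound applies for large $C$.
\end{proof}

The tree is too large to store, so we traverse it depth-first in
\emph{batches} of at most $M$ nodes of equal depth. We expand all nodes of
a batch together, divide their children into as few batches as possible,
and handle these one by one. For an expanded node, we keep only its sample,
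its ranges, and the array positions at which its pieces end. We discard
this information when its batch is finished.

\begin{lemma}\label{lem:batch}
The traversal has $r^{O(1)}(1+n/(kM))$ batches. It uses $r^{O(1)}M$ words
and $r^{O(1)}n$ time per batch. The stored nodes that contain a given
object can be listed in $r^{O(1)}$ time per listed node.
\end{lemma}

\begin{proof}
The number of batches of depth $j+1$ is at most the number of batches of
depth $j$ plus $1/M$ times the number of nodes of depth $j+1$. The height
is less than $r$, so the first claim follows from Lemma~\ref{lem:tree}. We
store one batch and its children for each depth, which gives the space
bound. Given an object in an expanded node, we can find the children that
contain it in $r^{O(1)}$ time. Starting at the root, this lists the stored
nodes that contain it. By Lemma~\ref{lem:tree}, doing so for all of $S$
takes $r^{O(1)}n$ time. Two such scans expand a batch. The first draws all
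samples by reservoir sampling, and the second counts the objects in the
ranges and delimits the pieces.
\end{proof}

It remains to search a batch of leaves. For this, we spread the input
evenly over $k$ rows. We cut the array into blocks of $k$ consecutive
positions and send position $o$ of block $j$ to row $(o+H(j))\bmod k$.
Here, $H$ is a random polynomial over $\F$ of degree less than
$L=\lceil6\log n\rceil$, drawn anew for each batch of leaves, whose values
we regard as integers. A row has at most one object in each block, and we
can find it in $O(L)$ time.

\begin{lemma}\label{lem:rows}
With probability at least $1-1/n$, for all batches of leaves, every stored
node $Q$ has at most $L+4|Q|/k$ objects in every row.
\end{lemma}

\begin{proof}
Let $W$ be the number of objects of $Q$ in a fixed row. Objects in the same
block get different rows, and $L$ objects from different blocks all get
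this row with probability at most $(2/k)^L$. Thus the expectation of
$W(W-1)\cdots(W-L+1)$ is at most $(2|Q|/k)^L$. By Markov's inequality,
$\Pr[W>L+4|Q|/k]\le2^{-L}\le n^{-6}$. There are at most $n^5$ combinations
of a batch, a node, and a row.
\end{proof}

\begin{theorem}\label{thm:main}
For every witness problem with a sampling rule and every $\eps>0$, there is
a $\delta>0$ such that the following holds for
$2^{(\log n)^{2/3}}\le s\le n^{1-\eps}$. With $O(s)$ words, we can find a
witness among $n$ objects, or determine that there is none, in expected
time $O(n^2/s^{1+\delta})$.
\end{theorem}

\begin{proof}
Set $\mu=\lfloor s/(kr)\rfloor$ and $M=\Lambda\mu$, and traverse the search
tree. Given a batch of leaves, we distribute them over $\Lambda$ columns,
with at most $\mu$ leaves per column. Cell $X[i,\ell]$ has $L+4$ slots for
each leaf of column $\ell$. They hold the objects of this leaf in row $i$,
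in array order. Unused slots hold a dummy object, marked by a flag that the
witness test rejects. Thus $m=O(\mu L)$.

Suppose that the event of Lemma~\ref{lem:rows} occurs. Then the slots
suffice, since a leaf has at most $k$ objects. To read a row of $X$, we
enumerate its objects and list the stored nodes that contain them. By
Lemmas~\ref{lem:tree}--\ref{lem:rows}, this takes time
\[
  O(\Lambda m)+r^{O(1)}\sum_Q(L+4|Q|/k)=r^{O(1)}n/k,
\]
provided that $\Lambda s\le n$.

The map $T$ has one output for each of the $\mu$ leaves of a column. This
output is the sum, over all pairs of slots of the leaf, of $T_0$ applied to
the corresponding subvectors of the arguments. By Lemma~\ref{lem:form},
$T(E_\ell,\dots,E_\ell)$ lists the numbers of witnesses in the leaves of
column $\ell$. These numbers are exact if $k^2<|\F|$. Moreover,
$\tau=O(\mu(kL)^2n^{\eps/2})$. By Theorem~\ref{thm:table}, we obtain the
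numbers for the whole batch in time
\[
  r^{O(1)}n\Lambda^{1-\gamma}+\Lambda^{O(1)}s\,n^{\eps/2}.
\]
If one of them is nonzero, we collect that leaf in one scan and search it
directly.

We choose $\beta$ so small that all factors $r^{O(1)}$ in this proof are at
most $\Lambda^{\gamma/2}$. We choose $\alpha$ so small that $k^2\le s$ and
that the factor $\Lambda^{O(1)}$ above, as well as $\Lambda$, is at most
$n^{\eps/2}$. Then both provisos hold, and the second term in the time for
a batch is at most $n$. The space is
$O(kmw)+r^{O(1)}M=O(sLw/r)+r^{O(1)}\Lambda s/k=O(s)$, as $k\ge\Lambda^8$.
By Lemma~\ref{lem:batch}, there are $r^{O(1)}n/(\Lambda s)$ batches. The
total time is therefore
\[
  r^{O(1)}\frac{n^2}{s\Lambda^\gamma}
  =O\Big(\frac{n^2}{s^{1+\alpha\gamma/2}}\Big).
\]
We start over if we abort, if the slots overflow, or if the run exceeds
this time bound. This happens with probability at most $2/n$, and every
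completed run is correct.
\end{proof}

\subsection{Applications}

The three sampling rules below are the classic ones of Clarkson and
Shor~\cite{CS}, stated so as to allow degenerate inputs.

\begin{lemma}\label{lem:planes}
Let the objects be points in $\R^3$ and planes $z=ax+by+c$, and let a
witness be a point strictly above a plane. This problem has a sampling
rule.
\end{lemma}

\begin{proof}
If $R$ has no plane, we use one range that consists of all planes.
Otherwise, take the lower envelope of the planes in $R$, over a square that
contains the projections of all admissible points, and divide it into
$O(r)$ closed triangles. For each triangle, pick a plane $\pi\in R$ that
contains it. Its range consists of $\pi$ and of all planes that pass
strictly below one of its vertices. No other plane of $R$ is in this range.
The home of a point is the range of the first triangle whose projection
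contains the projection of the point. The homes of planes are arbitrary.

Suppose that a point lies above a plane $\pi'$, and let $\pi$ be the plane
picked for its home triangle. If the point lies above $\pi$, then $(*)$
holds. If not, $\pi'$ passes strictly below a point of the triangle, and
hence strictly below a vertex. So $\pi'$ is in the range.
\end{proof}

\begin{lemma}\label{lem:segments}
Let the objects be points and relatively open segments in $\R^2$, and let a
witness be two distinct objects that intersect. This problem has a sampling
rule.
\end{lemma}

\begin{proof}
The objects in $R$ are pairwise disjoint. Their vertical decomposition
partitions the plane into $O(r)$ vertices, open edges, and open trapezoids.
Each of these faces lies in one object of $R$ or misses them all. The range
of a face consists of the objects that meet it, and homes are arbitrary.
Two objects with a common point are both in the range of the face that
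contains this point.
\end{proof}

For the last rule, we use the fact that the boundary of an intersection of
$r$ congruent balls in $\R^3$ has $O(r)$ vertices, circular edges, and
faces, and that each face is spherically convex if there are at least two
distinct balls; see~\cite{CS}.

\begin{lemma}\label{lem:balls}
Let the objects be points in $\R^3$, and let a witness be two points at
distance more than $\sqrt t$, for a given positive integer $t=n^{O(1)}$.
This problem has a sampling rule.
\end{lemma}

\begin{proof}
We treat $t$ as an extra coordinate of every object. Let $K$ be the
intersection of the closed balls of radius $\sqrt t$ around the points of
$R$. Since $R$ has no witness, $R\subseteq K$. Fix $o\in R$. In each face of
$\partial K$, choose the lexicographically smallest point of one edge, and
join it to every edge of the face by great-circle arcs. This covers
$\partial K$ by $O(r)$ closed patches; if $K$ is a ball, we use a single
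patch. Each patch is a semialgebraic set of constant complexity, defined by
$t$ and $O(1)$ points of $R$. Thus, by quantifier elimination~\cite{BPR},
all tests below can be done exactly within the required time.

Each $c\in R$ gets a range that consists of $c$ and all points at distance
more than $\sqrt t$ from $c$. Each patch gets a range that consists of the
points at distance more than $\sqrt t$ from some point of the patch. The
latter ranges contain no point of $R$. The home of $q\in K$ is the range of
the first patch that has a point $x$ with $q$ on the segment $ox$. Such a
patch exists because $K$ is compact and convex. Other homes are arbitrary.

If $Q\not\subseteq K$, a range of the first kind contains a witness.
Otherwise, let $(p,q)$ be a witness in $Q$, and let $x$ be as above for
$q$. We have $|p-o|\le\sqrt t<|p-q|$. Since the distance to $p$ is convex,
$|p-x|>\sqrt t$. Thus $p$ lies in the home of $q$.
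\end{proof}

\begin{theorem}\label{thm:apps}
For every $\eps>0$ and every polynomial bound on the integer coordinates,
there is a $\delta>0$ such that, for
$2^{(\log n)^{2/3}}\le s\le n^{1-\eps}$, each of the following tasks takes
expected time $O(n^2/s^{1+\delta})$ with $O(s)$ words:
\begin{enumerate}
\item[(i)] finding the diameter of $n$ points in $\R^2$ or $\R^3$;
\item[(ii)] finding a closest red-blue pair among $n$ red and blue points
in $\R^2$;
\item[(iii)] deciding whether any two of $n$ segments in $\R^2$ intersect;
\item[(iv)] deciding whether a polygon with $n$ vertices is simple.
\end{enumerate}
\end{theorem}

\begin{proof}
In each case we apply Theorem~\ref{thm:main} to an array of $O(n)$ objects,
each of which we compute from the input when it is needed.

For (i), we use Lemma~\ref{lem:balls} in a binary search for the squared
diameter. After doubling all coordinates, positive thresholds suffice. For
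(ii), we have $|p-q|^2<t$ exactly if the point $(p,\,t-|p|^2)$ lies above
the plane $z=|q|^2-2\ip{q}{(x,y)}$. We turn the red points into points and
the blue points into planes, and we use Lemma~\ref{lem:planes} in a binary
search on $t$. The searches cost a factor $O(\log n)=s^{o(1)}$, which we
absorb by decreasing $\delta$.

For (iii), we split each segment into its distinct endpoints and the open
segment between them, and we use Lemma~\ref{lem:segments}. For (iv), we
first check that no edge has length zero. Then the polygon is simple
exactly if its $n$ vertices and its $n$ open edges are pairwise disjoint,
so Lemma~\ref{lem:segments} applies again.
\end{proof}

These results are consistent with the lower bound for sorting, since the
algorithm learns only one number for each leaf and never obtains the leaves
themselves, except for the last one. The method has two limitations. It
needs a workspace much larger than $w$, so it gives nothing for
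polylogarithmic $s$. It also needs $D$ to be a constant. A Voronoi vertex
is certified by the absence of all other points from a circle, so
quantities such as the largest empty circle are not covered.

\end{document}
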